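# Long-range random field Ising models are ordered up to the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Affonso, Bissacot and Maia proved that the Ising model with couplings $\|x-y\|^{-\alpha}$ in dimension $d\ge3$ stays ordered in a weak Gaussian or Bernoulli field at sufficiently low temperature. We prove this at every temperature below the critical temperature of the pure model, and for every i.i.d. symmetric field, with no moment assumption. The proof also covers all exponents for which order is possible in dimensions one and two.

## 1. Introduction

Let $J:\mathbb Z^d\to[0,\infty)$ be even and summable, with $J(0)=0$. Write $J_{xy}=J(x-y)$ and $J(S,T)=\sum_{x\in S,y\in T}J_{xy}$. Distances are in the sup norm $|\cdot|$. For finite $\Lambda$, let $\Omega_\Lambda$ be the set of $\sigma\in\{\pm1\}^{\mathbb Z^d}$ equal to $+1$ outside $\Lambda$, and put
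$$\mathcal J(\sigma)=\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\sigma_x\sigma_y,\qquad Z(h)=\sum_{\sigma\in\Omega_\Lambda}\exp\Big(\beta\mathcal J(\sigma)+\beta\sum_{x\in\Lambda}h_x\sigma_x\Big).$$
As $\Lambda\uparrow\mathbb Z^d$, the corresponding Gibbs measures converge to the plus state $\mu^+_{\beta,h}$. The minus state $\mu^-_{\beta,h}$ is defined similarly. The model is *ordered* if these two states differ for almost every $h$. Let
$$m(\beta)=\mu^+_{\beta,0}(\sigma_0),\qquad \beta_c=\inf\{\beta:m(\beta)>0\}.$$

### Previous results

For nearest-neighbour couplings in $d\ge3$, Bricmont and Kupiainen [BK] proved order for large $\beta$ and weak symmetric sub-Gaussian fields. Ding and Zhuang [DZ] gave a short proof for Gaussian fields. Ding, Liu and Xia [DLX] extended the Gaussian result to every $\beta>\beta_c$. They use Pisztora's coarse graining, Bodineau's slab theorem and exponential mixing, which are short-range tools.

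For $J(z)=\|z\|^{-\alpha}$, order in a weak Gaussian field is known, **for sufficiently large $\beta$**, when
$$d\ge3,\ \alpha>d;\qquad d=2,\ 2<\alpha\le3;\qquad d=1,\ 1<\alpha<3/2. \tag{1.1}$$
The first case is due to Affonso, Bissacot and Maia [ABM], who also allow Bernoulli fields. The other two are due to Ding, Huang and Maia [DHM], after a partial result in [COP]. For all other $\alpha>d$, Aizenman and Wehr [AW] proved that a Gaussian field destroys order. To my knowledge these are the best previous results.

### Results

We assume one of the following.

* **(S)** $d\ge3$, $\sum_z|z|J(z)<\infty$, and $J>0$ on the coordinate unit vectors. In this case set $s=1$.
* **(L)** $J(z)\asymp|z|^{-d-s}$ for $z\neq0$, where $0<s\le1$, and either $s<d/2$ or $(d,s)=(2,1)$.

Together these cover all of (1.1).

**Theorem 1.** *Assume (S) or (L). For every $\beta_0>\beta_c$ and $\delta>0$ there is $\varepsilon>0$ with the following property. If the $h_x$ are i.i.d., symmetric, and satisfy $\mathbb E(|h_0|\wedge1)\le\varepsilon$, then*
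$$m(\beta)-\delta\ \le\ \mathbb E\,\mu^+_{\beta,h}(\sigma_0)\ \le\ m(\beta)\qquad\text{for all }\beta\ge\beta_0 .$$
*In particular, if $\delta<m(\beta_0)$, the model is ordered at every $\beta\ge\beta_0$.*

The lower bound is the new statement. The upper bound follows from the inequality of Ding, Song and Sun [DSS, Theorem 1.1], which gives, for every field,
$$\mu^+_{\beta,h}(\sigma_x)-\mu^-_{\beta,h}(\sigma_x)\le 2m(\beta). \tag{1.2}$$

Theorem 1 contains the phase transition theorems of [ABM], [DHM] and [DLX], and goes further in three ways.

1. For long-range couplings it replaces "large $\beta$" by $\beta>\beta_c$. This threshold is optimal by (1.2).
2. It applies to $h=\lambda g$ for any i.i.d. symmetric $g$, Cauchy for instance, once $\lambda$ is small. This appears to be new even for nearest-neighbour couplings at low temperature.
3. The couplings need only be comparable to a power law, and under (S) no regularity is required.

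The constant $\varepsilon$ is not explicit. For Gaussian fields we get a complete classification at weak disorder.

**Corollary 2.** *Let $d\ge1$, $\alpha>d$, $J(z)=\|z\|_1^{-\alpha}$, and $h=\lambda g$ with $g$ i.i.d. standard Gaussian. Fix $\beta>0$. The model is ordered for all sufficiently small $\lambda>0$ if and only if (1.1) holds and $\beta>\beta_c$.*

*Proof.* Theorem 1 gives "if". Outside (1.1), use [AW]. Within (1.1), $J$ is reflection positive and its random walk is transient, so $m(\beta_c)=0$ by [ADS]. Then (1.2) excludes order for $\beta\le\beta_c$. ∎

### Method and inputs

Section 3 proves a Peierls estimate for block magnetizations of the pure model at every $\beta>\beta_c$. It localizes the Lebowitz–Pfister proof that the surface tension is positive ([LP]; see also the appendix of [Se]). Section 4 builds contours from a Whitney decomposition.

Section 5 bounds the effect of flipping the field inside a contour. This follows [DZ] and the coarse graining of [FFS]. Locating a disconnected contour by a much coarser covering is an idea of [ABM]. Scale-dependent density thresholds, and a scale-by-scale treatment of $(d,\alpha)=(2,3)$, appear in [DHM].

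Section 6 transfers the pure estimate to the disordered model. In place of mixing, it uses that the free energy of a contour is a Lipschitz function of the surrounding spins. The averaging over cuts there is akin to the minimal section argument in the Wulff construction [Bo].

We use the Griffiths, Holley and bounded-differences inequalities, and two further facts.

* For summable, irreducible, translation-invariant ferromagnetic couplings on $\mathbb Z^d$, the function $m$ is continuous on $(\beta_c,\infty)$ (Raoufi [Ra, Corollary 1]).
* $m(\beta)\to1$ as $\beta\to\infty$. By Griffiths' inequality this follows from Peierls' argument if $d\ge2$, and from [FS] if $d=1$.

## 2. Preliminaries

Rescaling $\beta$ and $h$, we assume $\sum_zJ(z)=1$. Fix $\beta_0>\beta_c$, and set $\beta_1=(\beta_c+\beta_0)/2$, $m_1=m(\beta_1)>0$ and $m=m(\beta)$. Constants $c,C$ depend only on $d,J,\beta_0$. **All choices below are uniform in $\beta\ge\beta_0$ and in all large $\Lambda$.**

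Put $\psi(\ell)=\ell^{-s}$, except that $\psi(\ell)=(1+\log\ell)/\ell$ in case (L) with $s=1$. Put $\Phi(\ell)=\ell^d\psi(\ell)$. Then
$$\sum_zJ(z)\min(1,|z|/\ell)\le C\psi(\ell). \tag{2.1}$$
We write $\partial S$ for the nearest-neighbour edge boundary of $S$, and note that
$$|S\triangle(S+z)|\le d|z|\,|\partial S|. \tag{2.2}$$

A *cube* is a lattice cube of side $3^j$, $j\ge0$, centred at a point of $3^j\mathbb Z^d$. Two cubes are nested or disjoint. By (2.1), a cube $Q$ of side $\ell$ has $J(Q,Q^c)\le C\Phi(\ell)$.

Let $Q^*$ be the union of $Q$ and the $3^d-1$ cubes of the same side that touch it. We call $Q^*$ a *box*, and these $3^d$ cubes its *cells*. Every cube of side at least 3 is a box.

The volume $\Lambda$ is a cube centred at 0, larger than all the fixed scales chosen below. We write $\mu_h$ for the Gibbs measure on $\Omega_\Lambda$, $\mu=\mu_0$, and $\mathbb Q(dh,d\sigma)=\mathbb P(dh)\mu_h(d\sigma)$. Define
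$$u(S)=\frac1{|S|}\Big(\sum_{x\in S\cap\Lambda}\sigma_x+m|S\setminus\Lambda|\Big).$$
Thus sites outside $\Lambda$ count as $m$.

**Lemma 2.1.** *Let $\rho$ be a pseudometric on a box $Q$ of side $\ell=3^k$. For $0\le j<k$,*
$$\ell^{-d}\sum_{x,y\in Q}\rho(x,y)\le C\ell\,3^{-(d+1)j}\sum_{x,y\in Q,\ |x-y|\le2\cdot3^j}\rho(x,y). \tag{2.3}$$
*Moreover,*
$$\psi(\ell)\ell^{-d}\sum_{x,y\in Q}\rho(x,y)\le C\sum_{x,y\in Q}J_{xy}\rho(x,y). \tag{2.4}$$

*Proof.* Partition $Q$ into cubes of side $3^j$. The function $\bar\rho(q,q')=\sum_{x\in q,y\in q'}\rho(x,y)$ on these cubes satisfies the triangle inequality. Join $q$ to $q'$ through face-adjacent cubes, changing the coordinates in order. If $q=q'$, go to a neighbour and back. Each adjacent pair is used at most $C(\ell/3^j)^{d+1}$ times, which gives (2.3).

For $j=0$ only nearest neighbours are used, so (2.4) follows under (S). Under (L) with $s=1$, sum (2.3) over $j$. Under (L) with $s<1$, use $J_{xy}\ge c\ell^{-d-s}$ for distinct $x,y\in Q$. ∎

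Taking $\rho(x,y)=|1_A(x)-1_A(y)|$ gives, for finite $A$,
$$D_k(A):=\sum_{Q\text{ cube of side }3^k}\min\big(|Q^*\cap A|,|Q^*\setminus A|\big)\le \frac{C\,J(A,A^c)}{\psi(3^k)}. \tag{2.5}$$

**Lemma 2.2** (Ginibre [Gi], Lebowitz [Le]). *Consider two measures on $\Omega_\Lambda$ with weights $\exp\sum_SK_S\sigma_S$ and $\exp\sum_SK'_S\sigma_S$, where $\sigma_S=\prod_{x\in S}\sigma_x$ and $|K'_S|\le K_S$. Their two-point functions satisfy*
$$g_{xy}-g'_{xy}\ge|g_{zx}g'_{zy}-g'_{zx}g_{zy}|\qquad(x,y,z\in\mathbb Z^d).$$

*Proof.* Sample $\sigma,\sigma'$ independently and put $\zeta=\sigma\sigma'$. Given $\zeta$, the law of $\sigma$ has couplings $K_S+K'_S\zeta_S\ge0$. By Griffiths' inequality, $\sigma_x\sigma_y(1-\zeta_x\zeta_y)(1\pm\zeta_z\zeta_x)$ has nonnegative mean. Expanding gives the claim. ∎

**Lemma 2.3.** *For $\gamma\in(0,1)$ there are $H,\varepsilon>0$ and a power $r$ of 3 with the following property. There is a measure $\pi$, a product over the cubes $b\subset\Lambda$ of side $r$, such that $\pi(u(b))\le m+\gamma$ and $\pi$ stochastically dominates:*

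*(a) the laws of $\sigma|_\Lambda$ and $-\sigma|_\Lambda$ under the weight $e^{\beta(\mathcal J+V)}$, whenever one spin flip changes $V$ by at most $2H$;*

*(b) the $\mathbb Q$-law of $(\tau\sigma)|_\Lambda$, whenever $\mathbb E(|h_0|\wedge1)\le\varepsilon$ and $\tau\in\Omega_\Lambda$ is deterministic and constant on each $b$.*

*Proof.* Consider the mean of $\sigma_0$ in $[-j,j]^d$ with plus boundary condition and constant field $1/j$. It is continuous in $\beta$ and decreases to $m(\beta)$ as $j\to\infty$. By Dini's theorem and $m(\beta)\to1$, the convergence is uniform on $[\beta_0,\infty)$.

Take $j$ large, $H=1/j$ and $r\gg j$. The plus measure $\nu_b$ on $b$ with field $H$ then has $\nu_b(u(b))\le m+\gamma/2$. Let $\delta_+$ be the point mass at the all-plus configuration, and set
$$\pi=\bigotimes_b\big((1-\gamma/2)\nu_b+(\gamma/2)\delta_+\big).$$

In (a), Holley's criterion shows that $\nu_b$ dominates the conditional law of $\pm\sigma|_b$ given all other spins. Sampling the cubes one by one proves (a).

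In (b), condition on $h$. The same argument applies with $\nu_b$ if $|h_x|\le H$ throughout $b$, and with $\delta_+$ otherwise. The second case occurs independently for different $b$, with probability at most $r^d\varepsilon/H$. Choose $\varepsilon$ so that this is at most $\gamma/2$. ∎

The next lemma says that, with high probability, a Lipschitz observable can exceed its pure mean by little more than the deficit in magnetization.

**Lemma 2.4.** *Given $\eta\in(0,1)$, take $r,\varepsilon$ from Lemma 2.3 with $\gamma=\eta/2$, and let $h,\tau$ be as in (b). Suppose $|f(\xi)-f(\xi')|\le\sum_{y\in\Lambda}a_y|\xi_y-\xi'_y|$ on $\Omega_\Lambda$, where $a\ge0$ is constant on cubes of side $r$. Then for $t>0$,*
$$\mathbb Q\Big(f(\tau\sigma)>\mu(f)+\sum_{y\in\Lambda}a_y(m-\tau_y\sigma_y)+\eta\|a\|_1+t\Big)\le\exp\Big(-\frac{t^2}{8r^d\|a\|_\infty\|a\|_1}\Big).$$

*Proof.* The function $\tilde f(\xi)=f(\xi)+\sum a_y(\xi_y-m)$ is increasing, so it suffices to bound its upper tail under $\pi$. Couple $\mu$ monotonically below $\pi$, using (a). Since $\mu(\sigma_y)\ge m$, this gives $\pi(f)\le\mu(f)+\gamma\|a\|_1$. Hence $\pi(\tilde f)\le\mu(f)+\eta\|a\|_1$. Changing $\xi|_b$ changes $\tilde f$ by at most $4\sum_{y\in b}a_y$. Apply the bounded-differences inequality. ∎

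## 3. A Peierls estimate for the pure model

Call a box *$\gamma$-mixed* if it has cells $q,q'$, possibly equal, with $u(q)u(q')\le m^2-\gamma$. Averaging over $q,q'$ shows that a box $Q$ with $u(Q)^2\le m^2-\gamma$ is $\gamma$-mixed.

**Proposition 3.1.** *For $\gamma\in(0,1)$ there are $c(\gamma)>0$ and $\ell_0$ such that, for disjoint boxes $Q_1,\dots,Q_p$ of sides $\ell_i\ge\ell_0$,*
$$\mu(\text{all }Q_i\text{ are }\gamma\text{-mixed})\le e^{-c(\gamma)\beta W},\qquad W=\sum_i\Phi(\ell_i).$$

*Proof.* The function $m$ is bounded, monotone and continuous on $[\beta_1,\infty)$. So we can choose $\theta>0$ such that $(1-\theta)\beta_0\ge\beta_1$ and $m((1-\theta)\beta)^2\ge m^2-\gamma/8$ for all $\beta\ge\beta_0$.

Fix cells $q_i,q_i'$ of each $Q_i$ and put $V=\sum_i\Phi(\ell_i)u(q_i)u(q_i')$. This is a polynomial in the spins with nonnegative coefficients. For $t\in[0,1]$, and $\kappa>0$ to be chosen, consider the two weights
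$$\exp\beta\big[(1-\theta+\theta t)\mathcal J\pm\kappa tV\big].$$
Write $Z_t$, $\langle\cdot\rangle_t$ and $g_{xy}$ for the partition function, expectation and two-point function with the plus sign. Use primes for the minus sign. Griffiths' inequalities give
$$g_{xy}\ge m_1^2,\qquad\langle V\rangle_t\ge(m^2-\gamma/8)W.$$

Let $\chi_{xy}=g_{xy}-g'_{xy}\ge0$. Lemma 2.2 gives
$$\Big|\frac{g'_{zx}}{g_{zx}}-\frac{g'_{zy}}{g_{zy}}\Big|\le m_1^{-4}\chi_{xy}.$$
Let $\rho\le\chi$ be the shortest-path pseudometric on $Q_i$ with edge lengths $\chi$. Since $g'_{zz}/g_{zz}=1$, summing along a path gives $\chi_{zx}\le m_1^{-4}\rho(z,x)$. Therefore, by (2.4) and disjointness,
$$\langle V\rangle_t-\langle V\rangle'_t\le9^d\sum_i\psi(\ell_i)\ell_i^{-d}\sum_{x,y\in Q_i}\chi_{xy}\le C_1\big(\langle\mathcal J\rangle_t-\langle\mathcal J\rangle'_t\big).$$
Take $\kappa=\theta/C_1$. Then
$$\frac1\beta\frac d{dt}\log\frac{Z_t}{Z'_t}=\theta\big(\langle\mathcal J\rangle_t-\langle\mathcal J\rangle'_t\big)+\kappa\big(\langle V\rangle_t+\langle V\rangle'_t\big)\ge2\kappa\langle V\rangle_t .$$
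Since $Z_0=Z_0'$, integration yields
$$\mu(e^{-\beta\kappa V})\le\mu(e^{\beta\kappa V})\,e^{-2\beta\kappa(m^2-\gamma/8)W}. \tag{3.1}$$

By Jensen's inequality, $\log\mu(e^{\beta\kappa V})\le\beta\kappa\langle V\rangle_1$. One spin flip changes $V$ by at most $C\psi(\ell_0)$. So for large $\ell_0$, Lemma 2.3(a) applies to $\langle\cdot\rangle_1$ with $\gamma'=\gamma/40$ in place of $\gamma$. For each cell $q$,
$$\pm u(q)-m\le|q|^{-1}\sum_{x\in q\cap\Lambda}(\pm\sigma_x-m).$$
By Chebyshev's inequality under $\pi$, the event $|u(q)|>m+2\gamma'$ therefore has $\langle\cdot\rangle_1$-probability at most $\gamma'$ when $\ell_0$ is large. Thus $\langle V\rangle_1\le(m^2+\gamma/4)W$.

Now (3.1) and Markov's inequality give
$$\mu\big(V\le(m^2-\gamma)W\big)\le e^{-\beta\kappa\gamma W/2}.$$
The sum over the $9^{dp}$ choices of cells is absorbed when $\ell_0$ is large. ∎

Fix $\eta\in(0,m_1/2)$ and a power $L$ of 3. A *block* is a cube of side $L$. A block $B$ is *good with sign* $\omega\in\{\pm1\}$ if $\omega u(B')\ge m-\eta$ for every block $B'\subset B^*$. It is *bad* if it is good with neither sign.

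**Proposition 3.2.** *There is $c>0$, independent of $\eta$, such that for $L\ge L_0(\eta)$ and every finite set $Y$ of blocks,*
$$\mu(\text{all blocks of }Y\text{ are bad})\le\exp\big(-c\beta\eta^{1-s/d}\Phi(L)|Y|\big).$$

It will be essential that $\eta^{1-s/d}$ is much larger than $\eta$.

*Proof.* Losing a factor $3^d$ in $|Y|$, assume that the boxes $B^*$, $B\in Y$, are disjoint. Let $\ell=3^{-j}L$, with $j=j(\eta)$ chosen below. For large $L$,
$$\Phi(\ell')\ge c(\ell'/L)^{d-s}\Phi(L)\qquad(\ell\le\ell'\le3L). \tag{3.2}$$

Let $B$ be bad. Assume $u(B^*)\ge0$; otherwise replace $u$ by $-u$ in what follows. Some block $B'\subset B^*$ has $u(B')<m-\eta$. Since $u\ge-1$, the cubes $q\subset B'$ of side $\ell$ with $u(q)<m-\eta/2$ have total volume at least $\eta L^d/4$. So one of two cases holds.

*(i) Those with $0\le u(q)<m-\eta/2$ have volume at least $\eta L^d/8$.* They are $(m_1\eta/2)$-mixed. By (3.2), their $\Phi$-weights sum to at least $c\eta3^{js}\Phi(L)$.

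*(ii) Those with $u(q)<0$ have volume at least $\eta L^d/8$.* For such a $q$, consider the chain $q\subset\dots\subset B'\subset B^*$ in which each set is a cell of the next. It contains a box with $u\ge0$ that has a cell with $u<0$. This box also has a cell with $u\ge0$, so it is $m_1^2$-mixed. The maximal boxes $Q_i$ obtained in this way are disjoint and have total volume at least $\eta L^d/8$. By (3.2) and concavity, their weights sum to at least
$$c\Phi(L)\sum_i\big(|Q_i|/L^d\big)^{1-s/d}\ge c\eta^{1-s/d}\Phi(L).$$

Choose $j$ so that $c(m_1\eta/2)\,\eta3^{js}\ge1$, with $c(\cdot)$ from Proposition 3.1. One of the two cases holds for at least half of the blocks of $Y$. The resulting family of mixed boxes can be chosen in at most $C(\eta)^{|Y|}$ ways. Apply Proposition 3.1 to each family and take $L$ large. ∎

## 4. Contours

Let $B_v$ be the block centred at $Lv$. For a union of blocks $S$, write $\bar S=\{v:B_v\subset S\}$. A cube of side $3^kL$, $k\ge0$, has *level* $k$. Put
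$$\eta_k=\eta\Big(2-\frac1{k+1}\Big).$$

A cube $Q$ of level $k\ge1$ is *good with sign* $\omega$ if $\omega u(q)\ge m-\eta_k$ for all cubes $q\subset Q^*$ of level $k-1$. The same inequality then holds for the cubes of level $k$ in $Q^*$. Again, *bad* means good with neither sign.

If $Q$ is bad, then $Q^*$ contains a bad block. Otherwise all its blocks would be good with a common sign, since touching good blocks have equal signs, and $Q$ would be good.

Let $X\subset\mathbb Z^d$ be finite with $0\in X$. Put $B_X=\bigcup_{v\in X}B_v$ and $U_0=\bigcup_{v\in X}B_v^*$, and let $U_t$ be the set of sites within distance $t$ of $U_0$. A cube $Q$ of level at least 0 is *free* if $Q^*\cap B_X=\emptyset$. The maximal free cubes are the *Whitney cubes* of $X$. They have three properties.

* **(W1)** They partition $U_0^c$.
* **(W2)** A Whitney cube $Q$ of side $\ell$ has distance more than $\ell$ from $B_X$. Its parent $P$ is not free, so the box $P^*$, of side $9\ell$, contains both $Q^*$ and a block of $B_X$.
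* **(W3)** The levels of touching Whitney cubes differ by at most one. Otherwise the larger cube $Q$ and the parent $P$ of the smaller one would satisfy $P^*\subset Q^*$, making $P$ free.

**Construction.** Given $\sigma\in\Omega_\Lambda$, start with $X=\{0\}$. While some Whitney cube $Q$ is bad, add to $X$ the index of a bad block in $Q^*$, and say that $Q$ is *used*. Make all choices by a fixed rule. Each step adds a new bad block, and there are finitely many, so the process stops. A used cube is no longer free, so it is used only once.

At the end all Whitney cubes are good. By (W3), touching ones have the same sign. Let $A$ be the union of those with sign $-1$. We call $(X,A)$ the *contour* of $\sigma$.

A Whitney cube does not contain 0. So it either lies in $\Lambda$, or is disjoint from $\Lambda$ and has $u=m$. Hence $A\subset\Lambda$. Define
$$F=J(A\setminus U_L,\ A^c\setminus U_L),\qquad G=\Phi(L)|X|+F .$$

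For integers $n\ge2$, let $\mathcal X_n$ be the family of finite sets $X\ni0$ that are vertex sets of a tree with $\sum_{\text{edges }vv'}|v-v'|^{1/2}\le n$. Let $\mathcal C_n$ be the family of pairs $(X,S)$ such that $X\in\mathcal X_n$, $S$ is finite, $J(S,S^c)\le n$, and each edge of $\partial S$ has an endpoint within distance 1 of $X$.

**Lemma 4.1.** *For each contour there is $n\ge2$ such that $(X,\bar A)\in\mathcal C_n$ and $G\ge c\eta L^{d-s}n$.*

*Proof.* Each edge of $\partial\bar A$ has an endpoint in $\bar U_0$, hence within distance 1 of $X$. Put $E=|X|+J(\bar A,\bar A^c)$. We first count the used cubes. At most $|X|$ have level 0.

Let $Q$ be a used cube of level $k\ge1$. Since $Q^*$ meets $B_X$, every final Whitney cube meeting $Q^*$ has level at most $k$. Fix a sign $\omega$. Some $q\subset Q^*$ of level $k-1$ has $\omega u(q)<m-\eta_k$. Let $p$ be the fraction of $q$ not covered by Whitney cubes of sign $\omega$.

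If $q$ lies in a Whitney cube, that cube has sign $-\omega$, and $p=1$. Otherwise $q$ is a union of smaller Whitney cubes and blocks of $U_0$, so $\omega u(q)\ge m-\eta_{k-1}-2p$. In both cases $p\ge\eta/(2k(k+1))$. Using both signs, we get
$$\min\big(|Q^*\cap A|,|Q^*\setminus A|\big)+|Q^*\cap U_0|\ge c\eta k^{-2}3^{dk}L^d .$$
By (2.5) applied to $\bar A$, at most $C\eta^{-1}k^23^{-(d-s)k}E$ cubes of level $k$ are used.

By (W2), a point added using a cube of level $k$ is within distance $9\cdot3^k$ of an earlier point. Joining each new point to such an earlier point builds a tree on $X$. Since $d-s>1/2$, it satisfies $\sum|v-v'|^{1/2}\le C\eta^{-1}E$. Thus $(X,\bar A)\in\mathcal C_n$ with $n=\lceil C\eta^{-1}E\rceil$.

It remains to show $E\le CL^{s-d}G$. We have $\Phi(L)\ge L^{d-s}$. Under (S), (2.2) gives $J(\bar A,\bar A^c)\le C|\partial\bar A|\le C|X|$. Under (L), pairs meeting $\bar U_L$ contribute at most $C|X|$ to $J(\bar A,\bar A^c)$. The remaining pairs contribute at most $CL^{s-d}F$, because $J(B_v,B_{v'})\ge cL^{d-s}J_{vv'}$. ∎

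## 5. Entropy and the random field

**Lemma 5.1.** *Let $R\ge1$ be an integer and $T=1+n/\sqrt R$. There are at most $e^{CT}$ sets, each of size at most $CTR^d$, such that the $R$-neighbourhood of every $X\in\mathcal X_n$ lies in one of them. Also, $|\mathcal C_n|\le e^{Cn}$.*

*Proof.* Walk around the tree from $y_0=0$, using each edge twice. Let $y_i$ be the first vertex after $y_{i-1}$ at distance at least $R$ from it. Subadditivity gives $\sum|y_i-y_{i-1}|^{1/2}\le2n$. Let $Rz_i$ be a nearest point of $R\mathbb Z^d$ to $y_i$. Then
$$\sum_i\big(1+|z_i-z_{i-1}|^{1/2}\big)\le CT.$$
There are at most $e^{CT}$ such sequences, since $\sum_ze^{-\lambda(1+|z|^{1/2})}\le1/2$ for large $\lambda$. For each sequence take the union of the balls of radius $3R$ about the points $Rz_i$.

For the last claim take $R=1$, and note that a finite set is determined by its edge boundary. ∎

Let $\tau_S$ equal $-1$ on $S$ and $+1$ elsewhere. Following [DZ], define
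$$\Delta_S(h)=\beta^{-1}\log\frac{Z(\tau_Sh)}{Z(h)} .$$

**Lemma 5.2.** *If $\mathbb E(|h_0|\wedge1)\le\varepsilon$, then for finite $S,S'$ and $t>0$,*
$$\mathbb P(\Delta_S-\Delta_{S'}>t)\le\exp\Big(-\frac{t^2}{2v|S\triangle S'|}\Big), \tag{5.1}$$
*where $v=v(\varepsilon)\to0$ as $\varepsilon\to0$.*

*Proof.* By symmetry, $\Delta_S-\Delta_{S'}$ has the law of $\Delta_D$, where $D=S\triangle S'$. Changing the sign of $h_x$ changes $\beta^{-1}\log Z$ by at most $2|h_x|$. It also changes it by at most $2\sum_zJ(z)=2$, as the substitution $\sigma_x\to-\sigma_x$ shows. This is why no moments are needed.

Condition on all the $|h_x|$ and on $h$ outside $D$. Then $\Delta_D$ is an odd function of independent fair signs. Reveal them one at a time. The martingale increment at $x$ takes two opposite values, of modulus at most $2(|h_x|\wedge1)$. Hence
$$\mathbb Ee^{\lambda\Delta_D}\le\big(\mathbb E\cosh(2\lambda(|h_0|\wedge1))\big)^{|D|}\le\big(1+\varepsilon(\cosh2\lambda-1)\big)^{|D|}.$$
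Set $v=\sup_{\lambda>0}2\lambda^{-2}\log(1+\varepsilon(\cosh2\lambda-1))$. The expression is at most $4/\lambda$, and is $O(\varepsilon)$ for bounded $\lambda$, so $v\to0$. Chernoff's bound gives (5.1). ∎

**Proposition 5.3.** *Let $(\Delta_S)$ be any process indexed by finite subsets of $\mathbb Z^d$ that satisfies $\Delta_\emptyset=0$ and (5.1). If $v\le v_0(\eta)$, then with probability at least $1-\eta$, we have $\Delta_A\le n$ for all $n\ge2$ and all $(X,A)\in\mathcal C_n$.*

*Proof.* **Step 1: counting.** Fix $n$. A finite union $S$ of cubes of side $3^k$ has *$k$-complexity at most $t$* if there is a family $\mathcal F$ of cubes of side $3^k$ such that:

* every edge of $\partial S$ has an endpoint in a cube of $\mathcal F$;
* all these cubes lie in the $3^{k+2}$-neighbourhood of one set $X\in\mathcal X_n$;
* $|\mathcal F|+(k+1)N+n3^{-dk}+\log n\le t$, where $N$ is the number of clusters of touching cubes in $\mathcal F$.

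There are at most $e^{Ct}$ such sets $S$. To see this, apply Lemma 5.1 with $R=9^{d(k+1)}$. It gives $e^{Ct}$ choices of a set $Y$ containing all the cubes, with $|Y|\le CtR^d$. Choose one point of $Y$ in each cluster. The number of subsets of $Y$ with at most $t/(k+1)$ points is at most
$$R^{dt/(k+1)}(1+R^{-d})^{|Y|}\le e^{Ct}.$$
Exploring the clusters from these points gives $e^{Ct}$ choices of $\mathcal F$. Choosing which faces make up $\partial S$ gives $e^{Ct}$ more.

**Step 2: approximation.** Let $(X,A)\in\mathcal C_n$. Let $A_k$ be the union of the cubes of side $3^k$ in which $A$ has the majority. Then $|A\triangle A_k|\le D_k(A)$.

Let $\mathcal F_k$ consist of the cubes of side $3^k$ containing an endpoint of an edge of $\partial A_k$. For $Q\in\mathcal F_k$, the box $Q^*$ contains at least $3^{dk}/2$ points of both $A$ and $A^c$. Hence $Q$ lies in the $4\cdot3^k$-neighbourhood of $X$, and by (2.5),
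$$|\mathcal F_k|\le2\cdot3^{-dk}D_k(A)\le C_0n/\Phi(3^k). \tag{5.2}$$
Let $K=K(n)$ be the least $k\ge1$ with $\Phi(3^k)>C_0n$. Then $A_K=\emptyset$, $|A|\le3^{dK}$ and $K\asymp\log n$. Our assumptions give $k3^{dk/2}\le C\Phi(3^k)$, so $3^{dK/2}\log n\le Cn$.

We claim that there are sets $S_0=A,S_1,\dots,S_K=\emptyset$ and numbers $t_k$ such that $S_k$ has $k$-complexity at most $t_k$, and
$$|S_k\triangle A|\le3^{dk}t_k,\qquad\sum_{k\le K}3^{dk/2}t_k\le Cn. \tag{5.3}$$
If $s<d/2$, take $S_k=A_k$ and $t_k=C(k+1)3^{-(d-s)k}n+\log n$.

**Step 3: the claim for $(d,s)=(2,1)$.** Take $t_0=Cn$ and $t_K=1+n9^{-K}+\log n$. Put
$$P_j=3^{-3j}\,\#\{(x,y)\in A\times A^c:|x-y|\le2\cdot3^j\},\qquad p_M=\min_{j\le M}P_j .$$
Then $\sum_jP_j\le CJ(A,A^c)\le Cn$. Since $Mp_M\le2\sum_{M/2<j\le M}P_j$,
$$\sum_{M=1,2,4,\dots}Mp_M\le Cn. \tag{5.4}$$

By (2.3), $D_M(A)\le C3^Mp_M$. So (5.2) gives $|\partial A_M|\le Cp_M$. For each power $M$ of 2, decompose $\partial A_M$ into edge-disjoint simple cycles $\Gamma$ of the dual lattice. The set $A_M$ is the symmetric difference of their interiors.

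Let $M\le k<\min(2M,K)$. Call $\Gamma$ *long* if $|\Gamma|\ge3^k$, and let $N_k$ be the number of long cycles. Let $A'$ be the symmetric difference of their interiors. Then
$$|A'\triangle A_M|\le\sum_{|\Gamma|<3^k}|\Gamma|^2\le C3^kp_M .$$

Let $S_k$ be the union of the cubes of side $3^k$ contained in $A'$. Let $\mathcal F$ consist of the cubes of side $3^k$ containing an endpoint of an edge of $\partial A'$. Each long cycle contributes a connected family of at most $C|\Gamma|3^{-k}$ cubes. So $|\mathcal F|\le Cp_M3^{-k}$, and $\mathcal F$ has at most $N_k$ clusters.

Each cube of $\mathcal F$ contains a cube of $\mathcal F_M$, so it lies in the $3^{k+2}$-neighbourhood of $X$. Every edge of $\partial S_k$ has an endpoint in a cube of $\mathcal F$, and these cubes cover $S_k\triangle A'$. Thus $|S_k\triangle A|\le C3^kp_M$, and we may take
$$t_k=Cp_M3^{-k}+(k+1)N_k+n9^{-k}+\log n .$$
Summing over the $k$ belonging to a given $M$, we have $\sum_k3^kN_k\le\frac32\sum_\Gamma|\Gamma|\le Cp_M$. Hence the first two terms of $t_k$ contribute at most $CMp_M$ to $\sum_k3^kt_k$. Now (5.3) follows from (5.4).

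**Step 4: chaining.** Let $\theta>0$ be a small constant. Consider all $n\ge2$, $k<K(n)$, integers $t\ge\log n$, and pairs $S,S'$ such that $S$ has $k$-complexity at most $t$, $S'$ has $(k+1)$-complexity at most $t$, and $|S\triangle S'|\le3^{d(k+1)}t$. By Step 1 and (5.1), the probability that some such pair has $\Delta_S-\Delta_{S'}>\theta3^{dk/2}t$ is at most
$$\sum_{n\ge2}C\log n\sum_{t\ge\log n}\exp\Big(Ct-\frac{\theta^2t}{2\cdot3^dv}\Big).$$
This tends to 0 with $v$. On the complementary event, take $t=\lceil t_k+t_{k+1}\rceil$ for the pair $S_k,S_{k+1}$. Then (5.3) gives
$$\Delta_A=\sum_{k<K}(\Delta_{S_k}-\Delta_{S_{k+1}})\le C\theta n\le n.\qquad∎$$

## 6. The probability of a contour

**Proposition 6.1.** *Choose $\eta$ small, then $L$ large, then $\varepsilon$ small. If $\mathbb E(|h_0|\wedge1)\le\varepsilon$, every contour $(X,A)$ with $|X|\ge2$ satisfies*
$$\mathbb Q\big(\sigma\text{ has contour }(X,A),\ \Delta_A\le\eta G/4\big)\le(L+2)e^{-c\eta G}.$$

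*Proof.* Take $r=r(\eta)$ from Lemma 2.4, and assume $L\ge r$. Write $\tau=\tau_A$ and $w=e^{\beta\mathcal J}$. Let $\mathcal B$ be the event that $B_v$ is bad for all $v\in X\setminus\{0\}$. It is nonempty and depends only on the spins in $U_0$.

For $\xi\in\Omega_\Lambda$ and integers $0\le t<L$, let $[\xi]_t$ be the set of $\xi'\in\Omega_\Lambda$ that agree with $\xi$ outside $U_t$. Define the finite functions
$$f_t(\xi)=\frac1\beta\log\frac{\sum_{\xi'\in[\xi]_t}w(\tau\xi')1_{\mathcal B}(\tau\xi')}{\sum_{\xi'\in[\xi]_t}w(\xi')},\qquad f=\frac1L\sum_{t=0}^{L-1}f_t .$$
Thus $-f_t$ is the free energy cost of the contour, given the surrounding spins.

**Step 1: the mean of $f$ in the pure model.** Multiplication by $\tau$ is a bijection of $\Omega_\Lambda$, so $\mu(e^{\beta f_t})=\mu(\mathcal B)$. Jensen's inequality and Proposition 3.2 give
$$\mu(f_t)\le-c\eta^{1-s/d}\Phi(L)|X|.$$

Next, split $\sum_{x\in A,y\notin A}J_{xy}\xi_x\xi_y$ as $I_t+I_t'$, where $I_t$ collects the pairs with both endpoints outside $U_t$. Since $w(\tau\xi)=w(\xi)e^{-2\beta(I_t+I'_t)}$,
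$$\mu(e^{\beta(f_t+2I_t)})\le\mu(e^{-2\beta I'_t})\le1.$$
The last inequality holds because changing the signs of some couplings of a ferromagnet cannot increase its partition function, as one sees by expanding the exponential. The Jensen and Griffiths inequalities now give $\mu(f_t)\le-2\mu(I_t)\le-2m^2F$. Averaging the two bounds,
$$\mu(f)\le-c\eta^{1-s/d}G. \tag{6.1}$$

**Step 2: Lipschitz constants.** Flip $\xi_y$ at a site $y\notin U_t$. Its interactions with sites $x\notin U_t$ having $\tau_x=\tau_y$ cancel between the numerator and denominator of $f_t$. So $f_t$ changes by at most $4\varphi_t(y)$, where
$$\varphi_t(y)=1_{y\notin U_t}\sum_xJ_{xy}\,1\{x\in U_t\text{ or }\tau_x\ne\tau_y\}.$$

Let $d_y=\operatorname{dist}(y,U_0)$. The function $\tau$ is constant on each component of $U_0^c$, so $\tau_x\ne\tau_y$ implies $|x-y|\ge d_y$. Thus $x$ contributes to $\varphi_t(y)$ only when $d_y-|x-y|\le t<d_y$. By (2.1),
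$$\frac1L\sum_{t<L}\varphi_t(y)\le C_2\psi(L).$$

Call a Whitney cube *near* if its level is 0 or 1, and *far* otherwise. Put $a=0$ on $U_0$ and $a=2C_2\psi(L)$ on near cubes. By (W2), the near cubes contribute at most $C\Phi(L)|X|$ to $\|a\|_1$.

Let $Q$ be a far cube of side $\ell$. The set $T_Q=U_L\cup\{x:\tau_x\ne\tau|_Q\}$ has distance at least $\ell/2\ge L$ from $Q$. For $y\in Q$ and all $t<L$,
$$\varphi_t(y)\le\varphi(y):=J(\{y\},T_Q)\le C\psi(L).$$

*Under (L)*, put $a=2\max_Q\varphi$ on $Q$. The distance bound gives $\max_Q\varphi\le C\min_Q\varphi$. So the far cubes contribute to $\|a\|_1$ at most
$$C\sum_{y\text{ far}}\varphi(y)\le C\big(J(U_L,U_L^c)+2F\big)\le CG.$$

*Under (S)*, let $a_y$ be twice the maximum of $\varphi$ on the cube of side $r$ containing $y$. We have $|\partial U_L|+|\partial A|\le CL^{d-1}|X|$. By (2.2), for large $L$ the far cubes contribute at most
$$Cr^dL^{d-1}|X|\sum_{|z|\ge L}|z|J(z)\le\eta G.$$

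In both cases $f$ satisfies the hypothesis of Lemma 2.4, with $\|a\|_1\le CG$ and $\|a\|_\infty\le C\psi(L)$.

**Step 3: the value of $f$ in the disordered model.** Suppose $\sigma$ has contour $(X,A)$. Every Whitney cube $Q\subset\Lambda$ then satisfies $\sum_{y\in Q}(m-\tau_y\sigma_y)\le2\eta|Q|$, and the other Whitney cubes are disjoint from $\Lambda$. The weight $a$ is constant on each Whitney cube, except on the far cubes under (S), where its total mass is at most $\eta G$. Hence
$$\sum_{y\in\Lambda}a_y(m-\tau_y\sigma_y)\le C\eta G.$$

Apply Lemma 2.4 with deviation $\eta G$. For large $L$, the exceptional event has probability at most
$$\exp\big(-c\eta^2G/(r^d\psi(L))\big)\le e^{-G}.$$
Outside it, (6.1) shows that every $\sigma$ with contour $(X,A)$ satisfies
$$f(\tau\sigma)\le-c\eta^{1-s/d}G+C\eta G\le-\eta G.$$
The last inequality holds for small $\eta$, because $c$ and $C$ do not depend on $\eta$ or $L$. Therefore $\sigma$ belongs to one of the $L$ events
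$$E_t=\{\sigma\in\mathcal B:\ f_t(\tau\sigma)\le-\eta G\}.$$

**Step 4: flipping the field.** Fix $t$. Put $U=U_t\cap\Lambda$, $h'=\tau h$ and $\Sigma=\sum_{x\in U_L}(|h_x|\wedge1)$. For every $\xi$,
$$\sum_{\xi'\in[\xi]_t}w(\xi')e^{\beta\sum_Uh'_x\xi'_x}\ge e^{\beta\sum_U|h_x|-C_3\beta\Sigma}\sum_{\xi'\in[\xi]_t}w(\xi'). \tag{6.2}$$
Indeed, keep only the terms with $\xi'_x=\operatorname{sign}h'_x$ at the sites of $U$ where $|h_x|>1$. Each such constraint reduces $\sum w$ by a factor of at most $1+e^{2\beta}\le e^{C\beta}$. At the other sites, use $h'_x\xi'_x\ge|h_x|-2(|h_x|\wedge1)$.

Now write $\sigma=\tau\xi'$, and sum the Gibbs weight over $E_t$ one class $[\xi]_t$ at a time. The function $f_t$ is constant on each class. Bound the field term in $U$ by $e^{\beta\sum_U|h_x|}$, use $f_t\le-\eta G$, and then use (6.2). This gives
$$Z(h)\mu_h(E_t)\le e^{-\beta\eta G+C_3\beta\Sigma}Z(\tau h),$$
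that is,
$$\mu_h(E_t)\le\exp\beta(-\eta G+C_3\Sigma+\Delta_A).$$

Since $|U_L|\le(5L)^dG$, for small $\varepsilon$ we have
$$\mathbb P(C_3\Sigma>\eta G/4)\le e^{-\eta G/4}(1+\varepsilon e^{C_3})^{|U_L|}\le e^{-\eta G/8}.$$
The probability in the proposition is therefore at most $e^{-G}+e^{-\eta G/8}+Le^{-\beta_0\eta G/2}$. ∎

## 7. Proof of Theorem 1

Choose $\eta\le\delta/5$ small enough for Proposition 6.1. Then choose $L$ large and $\varepsilon$ small.

Index $\Delta$ on unions of blocks by their sets of block indices. The resulting process satisfies (5.1) with $v=L^dv(\varepsilon)$, so Proposition 5.3 applies once $\varepsilon$ is small. Together with Lemma 4.1, it shows that with probability at least $1-\eta$, every contour satisfies $\Delta_A\le n\le\eta G/4$. The second inequality holds because $L$ is large.

Proposition 6.1 and Lemmas 4.1 and 5.1 now give, for large $L$,
$$\mathbb Q(|X|\ge2)\le\eta+(L+2)\sum_{n\ge2}e^{Cn-c\eta^2L^{d-s}n}\le2\eta .$$

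If $X=\{0\}$, every component of $U_0^c$ is unbounded, so $A=\emptyset$. The block $B=B_{(2,0,\dots,0)}$ is then a Whitney cube of sign $+1$, so $u(B)\ge m-\eta$. Therefore
$$\mathbb E\,\mu_h(u(B))\ge m-\eta-2\,\mathbb Q(|X|\ge2)\ge m-\delta .$$
Let $\Lambda\uparrow\mathbb Z^d$. By translation invariance, the left side converges to $\mathbb E\,\mu^+_{\beta,h}(\sigma_0)$. This proves the lower bound.

By symmetry, $\mathbb E\,\mu^-_{\beta,h}(\sigma_0)=-\mathbb E\,\mu^+_{\beta,h}(\sigma_0)$, so (1.2) gives the upper bound. If $\delta<m(\beta_0)$, the event $\{\mu^+_{\beta,h}\ne\mu^-_{\beta,h}\}$ has positive probability. It is translation invariant, so it has probability one. ∎

## References

* **[ABM]** L. Affonso, R. Bissacot, J. Maia, *Phase transitions in multidimensional long-range random field Ising models*, arXiv:2307.14150.
* **[ADS]** M. Aizenman, H. Duminil-Copin, V. Sidoravicius, *Random currents and continuity of Ising model's spontaneous magnetization*, Comm. Math. Phys. 334 (2015); arXiv:1311.1937.
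* **[AW]** M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).
* **[Bo]** T. Bodineau, *The Wulff construction in three and more dimensions*, Comm. Math. Phys. 207 (1999).
* **[BK]** J. Bricmont, A. Kupiainen, *Phase transition in the 3d random field Ising model*, Comm. Math. Phys. 116 (1988).
* **[COP]** M. Cassandro, E. Orlandi, P. Picco, *Phase transition in the 1d random field Ising model with long range interaction*, Comm. Math. Phys. 288 (2009).
* **[DHM]** J. Ding, F. Huang, J. Maia, *Phase transitions in low-dimensional long-range random field Ising models*, arXiv:2412.19281.
* **[DLX]** J. Ding, Y. Liu, A. Xia, *Long range order for three-dimensional random field Ising model throughout the entire low temperature regime*, Invent. Math. (2024); arXiv:2209.13998.
* **[DSS]** J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields (2023); arXiv:2107.09243.
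* **[DZ]** J. Ding, Z. Zhuang, *Long range order for random field Ising and Potts models*, Comm. Pure Appl. Math. (2024); arXiv:2110.04531.
* **[FFS]** D. Fisher, J. Fröhlich, T. Spencer, *The Ising model in a random magnetic field*, J. Stat. Phys. 34 (1984).
* **[FS]** J. Fröhlich, T. Spencer, *The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy*, Comm. Math. Phys. 84 (1982).
* **[Gi]** J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).
* **[Le]** J. Lebowitz, *Coexistence of phases in Ising ferromagnets*, J. Stat. Phys. 16 (1977).
* **[LP]** J. Lebowitz, C.-E. Pfister, *Surface tension and phase coexistence*, Phys. Rev. Lett. 46 (1981).
* **[Ra]** A. Raoufi, *Translation-invariant Gibbs states of the Ising model: general setting*, Ann. Probab. 48 (2020); arXiv:1710.07608.
* **[Se]** F. Severo, *Slab percolation for the Ising model revisited*, arXiv:2312.06831.
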